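\documentclass{amsart}
\usepackage[letterpaper,centering]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Roman{maintheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\e}{\varepsilon}
\newcommand{\pa}{\partial}
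\newcommand{\D}{\nabla}
\newcommand{\vp}{\varphi}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mean}[1]{\langle #1\rangle}

\title[Generic regularity for the parabolic thin obstacle problem]{Generic regularity of the free boundary for the parabolic thin obstacle problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the parabolic thin obstacle (or Signorini) problem with a smooth obstacle, in any dimension. We prove that for generic initial and boundary data the free boundary is a $C^1$ hypersurface in space-time, and that each compact set contains only finitely many of its non-regular points. These points have frequency $2$ or $3$ and persist under perturbations of the data, so the result is optimal. The main tool is a monotonicity formula for the difference of two arbitrary solutions.
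\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{The parabolic thin obstacle (or Signorini) problem}
Fix $n\ge2$, $T>0$, and a bounded smooth domain $\Omega\subset\R^n$ that meets the hyperplane $\{x_n=0\}$. Put $\cM=\Omega\cap\{x_n=0\}$, $\Omega_T=\Omega\times(0,T)$, $\cM_T=\cM\times(0,T)$ (\emph{the thin space}), and $\cH=\pa_t-\Delta$. Given $\psi\in C^\infty(\R^{n-1}\times\R)$ (\emph{the thin obstacle}), we call a continuous function $g$ on the parabolic boundary $\pa_p\Omega_T$ (\emph{the data}) \emph{admissible} if $g\ge\psi$ on $\pa_p\Omega_T\cap\overline{\cM_T}$. For such $g$ there is a unique $u\in C(\overline{\Omega_T})$, with $\D u,\pa_tu\in L^2_{\rm loc}$, such that $u=g$ on $\pa_p\Omega_T$ and
\[
u\ge\psi\ \text{ on }\cM_T,\qquad \cH u\ge0\ \text{ in }\Omega_T,\qquad \cH u=0\ \text{ in }\Omega_T\setminus\Lambda(u).
\]
Here $\Lambda(u)=\cM_T\cap\{u=\psi\}$ is \emph{the coincidence set}, and its relative boundary
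\[
\Gamma(u)=\pa_{\cM_T}\Lambda(u)
\]
is \emph{the free boundary}. We refer to \cite{DL76} for the origins of the problem.

Danielli, Garofalo, Petrosyan, and To \cite{DGPT17} proved the optimal regularity of $u$ and assigned to each free boundary point a \emph{frequency}, which is either $3/2$ or at least $2$. The points of frequency $3/2$ form \emph{the regular set} $\Gamma_{3/2}(u)$. Near them the free boundary is $C^{1,\alpha}$ in space and time \cite{PZ19}, and it is $C^\infty$ when $\psi=0$ \cite{BSZ17}. Parts of this theory have been extended to almost minimizers by Jeon and Petrosyan \cite{JP23,JP24}, and to variable coefficients by Arya and Shi \cite{AS24}.

\subsection{Non-regular points and generic regularity}
These results do not say how much of the free boundary is regular. For the solution $x_1^2-x_n^2$ with $\psi=0$, no free boundary point is regular. For smooth obstacles, the non-regular part of a time slice can even have infinite $(n-2)$-dimensional measure \cite{FR21}. One expects such behavior to be exceptional.

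In the classical obstacle problem, this expectation is Schaeffer's conjecture \cite{Sch74} that the free boundary is smooth for generic data. It was proved by Monneau \cite{Mon03} for $n=2$ and by Figalli, Ros-Oton, and Serra \cite{FRS20} for $n\le4$; see also \cite{Kim26}. For the time-independent Signorini problem, generic regularity was first studied by Fern\'andez-Real and Ros-Oton \cite{FR21}, and generic smoothness for $n\le4$ is due to Fern\'andez-Real and Torres-Latorre \cite{FT23}. In the parabolic Signorini problem, \cite{FR21} treats solutions that are monotone in time, and shows that at almost every time the non-regular points have dimension at most $n-2-\alpha_0$ for some $\alpha_0>0$. The singular sets of the Stefan problem and of its thin version are analyzed in \cite{FRS24} and \cite{CCT26}.

In an evolution problem one cannot hope to remove all non-regular points, because the coincidence set has to be able to appear, split, and disappear. The strongest possible form of Schaeffer's conjecture is therefore that, generically, the non-regular points are \emph{isolated in space-time}. We prove this in every dimension, with no monotonicity assumption. To our knowledge it is new even for $n=2$.

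\subsection{Main results and structure of the paper}
The generic singularities are modeled on the global solutions
\begin{gather}
\label{eq:P2}Ax'\cdot x'-ct-\big(\tr A+\tfrac c2\big)x_n^2,\\
\label{eq:P3}-|x_n|\Big(Ax'\cdot x'-ct-\tfrac13\big(\tr A+\tfrac c2\big)x_n^2\Big),
\end{gather}
where $t<0$, $c\ge0$, and $A\ge0$ is a symmetric matrix of size $n-1$.

\begin{maintheorem}\label{mthm:I}
Let $n\ge2$ and let $\psi$ be smooth. In the space of admissible data with the uniform norm there is a dense $G_\delta$ set for which the solution $u$ has the following properties.
\begin{enumerate}
\item Every compact subset of $\cM_T$ contains only finitely many points of $\Gamma(u)\setminus\Gamma_{3/2}(u)$.
\item $\Gamma(u)$ is a $C^1$ hypersurface of $\cM_T$. Its non-regular points are exactly the points where it is tangent to a time slice.
\item At a non-regular point, either the frequency is $2$ and all blow-ups have the form \eqref{eq:P2}, or it is $3$ and all blow-ups have the form \eqref{eq:P3} with $A>0$ and $c>0$. Near the point, $u-\psi$ is monotone in $t$ on $\cM_T$.
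\item Each non-regular point has a neighborhood in which every solution with sufficiently close data has exactly one non-regular point.
\end{enumerate}
\end{maintheorem}

Thus, in a compact set, the free boundary of a generic solution is entirely regular at all but finitely many times. By \cite{PZ19}, the time derivative $\pa_tu$ is then continuous away from a locally finite set of points.

Our second theorem is a version for almost every solution. It says that it is enough to lift and tilt the obstacle. Let $\cA_d$ be the finite-dimensional space of polynomials $q(x',t)$ that are affine in $x'$ and have degree at most $d$ in $t$.

\begin{maintheorem}\label{mthm:II}
For every compact $K\subset\cM_T$ there is $d=d(\Omega,T,K)$ with the following property. Given a smooth $\psi$ and a continuous $g$, let $\cA$ be the set of $q\in\cA_d$ such that $g$ is admissible for the obstacle $\psi-q$, and let $u_q$ be the corresponding solution. Then
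\begin{enumerate}
\item for a.e.\ $q\in\cA$, the conclusions of Theorem~\ref{mthm:I} hold for $u_q$ at the points of $K$;
\item for every bounded Borel set $B\subset\cA$,
\[
\int_B\#\big(K\cap\Gamma(u_q)\setminus\Gamma_{3/2}(u_q)\big)\,dq<\infty .
\]
\end{enumerate}
\end{maintheorem}

The works \cite{FRS20,FR21,FT23} use monotone one-parameter families of solutions and dimension reduction. For such families our conclusion is false when $n\ge3$ (Example~\ref{ex:mono}), and we argue differently. Let $w$ be the difference of two global solutions with zero obstacle, even in $x_n$, and let $w_r(X)=w(\sqrt2\,rX,-r^2)$. Let $\Pi$ be the orthogonal projection, in the Gaussian $L^2$ space, onto the span of the $n$ functions
\[
|X_n|-\frac{X_n^2}{\sqrt{2\pi}},\quad X_1|X_n|,\quad\dots,\quad X_{n-1}|X_n|.
\]
Our main observation is that
\[
r\longmapsto r^{-4}\big(\|\Pi w_r\|^2-\|w_r-\Pi w_r\|^2\big)\quad\text{is nonincreasing}.
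\]
If both solutions have a non-regular point at the origin, the limit of this quantity as $r\to0$ is nonpositive. On the other hand, the quantity is positive whenever $w_r$ is close to a nonzero affine function of $X'$. We apply this to translates of solutions in a suitable family with $n$ parameters, and find that the parameter is a Lipschitz function of the position of a non-regular point. Since $\cM_T$ also has dimension $n$, the area formula bounds the number of such points. At regular values of this Lipschitz map we obtain a nondegeneracy condition, which gives the rest of Theorem~\ref{mthm:I}.

The formula is related to Monneau's monotonicity formula \cite{Mon03,GP09}, in which one of the two solutions must be a polynomial. The use of an indefinite quadratic form follows the cone conditions in the theory of inertial manifolds \cite{MS88}. The last step is modeled on the proof that almost every linear perturbation of a function is a Morse function \cite{Mil65}. A similar role is played by nondegenerate singularities in mean curvature flow \cite{SX22}. We treat only the heat operator and a flat thin space, and we do not prove a Morse normal form for the free boundary at the non-regular points.

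\medskip
The remaining sections are arranged as follows.
\begin{itemize}
\item[-] Section~\ref{sec:prelim} collects the known results that we use.
\item[-] In Section~\ref{sec:mono} we prove the monotonicity formula (Theorem~\ref{thm:mono}).
\item[-] In Section~\ref{sec:simple} we introduce simple points, and show that they are isolated and stable (Theorem~\ref{thm:stable}) and that the free boundary is $C^1$ near them (Theorem~\ref{thm:structure}).
\item[-] In Section~\ref{sec:generic} we show that generically all non-regular points are simple, and prove Theorems~\ref{mthm:I} and \ref{mthm:II}.
\item[-] Appendix~\ref{sec:ex} contains two examples.
\end{itemize}

\subsection{Notation}
We write $x=(x',x_n)$, and $B_r$, $B_r'$ for the balls centered at the origin in $\R^n$, $\R^{n-1}$. A point $(x',0,t)$ of the thin space is identified with $z=(x',t)\in\R^n$, and $|z|$ is its \emph{Euclidean} norm. We put $w^z=w(z+\cdot)$ and $w^\pm=\max\{\pm w,0\}$. For $\xi=(e,\beta)\in\R^{n-1}\times\R$, we let $\pa_\xi=\pa_e+\beta\pa_t$, where $\pa_e=e\cdot\D_{x'}$.

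We denote by $\gamma$ the standard Gaussian probability measure, by $(\cdot,\cdot)$ and $\|\cdot\|$ the inner product and norm of $L^2(\gamma)$, and by $\mean F=(F,1)$ the mean. The operator $-\Delta+X\cdot\D$ has eigenvalues $k=0,1,2,\dots$ in $L^2(\gamma)$, with Hermite polynomials as eigenfunctions. We let $\cP_k$ be the space of eigenfunctions with eigenvalue $k$ that are even in $X_n$. The corresponding semigroup $S(s)$ is compact on $L^2(\gamma)$ for $s>0$.

\section{Preliminaries}\label{sec:prelim}

If $u,\hat u$ are solutions with data $g,\hat g$ and obstacles $\psi,\hat\psi$, the maximum principle gives
\begin{equation}\label{eq:comp}
\sup_{\Omega\times(0,t)}|u-\hat u|\le\max\Big\{\sup|g-\hat g|,\ \sup_{\cM\times(0,t)}|\psi-\hat\psi|\Big\}.
\end{equation}
Solutions are locally Lipschitz in both $x$ and $t$, with bounds in terms of $\sup|u|$ and $\|\psi\|_{C^7(\cM_T)}$; see \cite{AU96,DGPT17} for $\D u$ and \cite{PZ19} for $\pa_tu$.

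To reduce to the zero obstacle, let $\cH'=\pa_t-\Delta_{x'}$ and
\[
E\psi=\psi+\frac{x_n^2}{2}\cH'\psi+\frac{x_n^4}{24}(\cH')^2\psi .
\]
Near $\cM_T$ we define the \emph{normalized solution}
\[
v(x,t)=\frac{u(x',x_n,t)+u(x',-x_n,t)}2-E\psi(x,t).
\]
It is even in $x_n$, equals $u-\psi\ge0$ on $\cM_T$, and satisfies
\begin{equation}\label{eq:v}
\cH v\ge f,\qquad \cH v=f\ \text{ off }\Lambda(u),\qquad\text{where } f=-\frac{x_n^4}{24}(\cH')^3\psi .
\end{equation}

All the arguments are local. We fix a compact set $K\subset\cM_T$ and $\rho\in(0,1)$ such that $z+\overline{B_{4\rho}}\times[-16\rho^2,16\rho^2]\subset\Omega_T$ for all $z\in K$. We also fix a radial $\zeta\in C_c^\infty(B_{\rho/2})$ with $0\le\zeta\le1$ and $\zeta=1$ in $B_{\rho/4}$. For a function $w$ defined near the origin, we set
\[
w_r(X)=(\zeta w)(\sqrt2\,rX,-r^2),\qquad X\in\R^n .
\]
If $w$ is bounded, a different choice of $\rho$ or $\zeta$ changes $w_r$ by $O(e^{-c/r^2})$ in $L^2(\gamma)$.

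The next proposition summarizes results of \cite[Chapters 6--11]{DGPT17} and \cite{PZ19}, with the frequency truncated at $4$. The extension of the obstacle used there differs from $E\psi$ by terms of parabolic order at least $5$ at the given point, which does not affect the statements.

\begin{proposition}\label{prop:known}
Every $z\in\Gamma(u)$ has a frequency $\kappa\in\{3/2\}\cup[2,4]$, with the following properties.
\begin{enumerate}
\item $\|v^z_r\|=O(r^\kappa)$ as $r\to0$. If $\kappa=3/2$, then $\|v_r^z\|$ is not $O(r^2)$.
\item If $\kappa<4$ and $r_j\to0$, then along a subsequence positive multiples of $v^z(r_jx,r_j^2t)$ converge locally uniformly in $\R^n\times(-\infty,0)$ to a \emph{blow-up} $P$. This is a nonzero solution with zero obstacle, even in $x_n$ and parabolically homogeneous of degree $\kappa$, and $P(\sqrt2\,\cdot,-1)\in H^1(\gamma)$.
\item If $\kappa=3/2$, then near $z$ all free boundary points are regular and, after a rotation in $x'$, $\Gamma(u)$ is a graph $x_{n-1}=\chi(x_1,\dots,x_{n-2},t)$ with $\chi\in C^{1,\alpha}$.
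\end{enumerate}
\end{proposition}

We also need the blow-ups of degree between $2$ and $3$. The gap below is the parabolic version of a result of Franceschini and Savin \cite{FS24}. We include a short proof.

\begin{lemma}\label{lem:gap}
Let $P$ be a blow-up of degree $\kappa\in[2,3]$. Then either $\kappa=2$ and $P$ has the form \eqref{eq:P2}, or $\kappa=3$ and $P$ has the form \eqref{eq:P3}.
\end{lemma}

\begin{proof}
Let $V=P(\sqrt2\,\cdot,-1)$, and let $p(y)$ be the Gaussian mean of $V(\cdot,y)$ over $\R^{n-1}$, for $y>0$. Then
\[
p''-yp'+\kappa p=0,\qquad p(0)\ge0,\qquad p'(0)\le0.
\]
Since $p\in L^2(\gamma)$, it is a multiple of the Hermite function, and all its derivatives grow at most polynomially. The derivative $p^{(j)}$ solves the same equation with $\kappa-j$ in place of $\kappa$. Hence $h=p'''$ satisfies $h(0)=-(\kappa-1)p'(0)$ and $h'(0)=\kappa(\kappa-2)p(0)$, and
\[
\int_0^\infty\big(h'^2+(3-\kappa)h^2\big)e^{-y^2/2}\,dy=-h(0)h'(0)=\kappa(\kappa-1)(\kappa-2)\,p(0)p'(0)\le0 .
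\]
If $\kappa<3$, then $h\equiv0$, so $p'(0)=0$. As $\pa_nV(\cdot,0+)\le0$, this normal derivative vanishes. Thus $V$ is an eigenfunction in all of $\R^n$, which forces $\kappa=2$ and $V\in\cP_2$. If $\kappa=3$, then $h'\equiv0$, so $p(0)=0$ and $V(\cdot,0)\equiv0$. The odd reflection of $V$ is then a Hermite polynomial of degree $3$. In both cases the Signorini conditions give $A\ge0$ and $c\ge0$.
\end{proof}

\section{A monotonicity formula for differences of solutions}\label{sec:mono}

\subsection{Differences of solutions}
We first isolate the properties of differences that will be used.

\begin{definition}\label{def:D}
Let $M>0$ and $0<R\le\rho$. A function $w$ on $B_\rho\times(-R^2,0)$ belongs to $\cD(M)$ if it is even in $x_n$, $|w|\le M$, $\D w\in L^2_{\rm loc}$, and, in the weak sense,
\[
|\cH w|\le Mx_n^4\ \text{ in }\{x_n\ne0\},\qquad \cH w^\pm\le Mx_n^4\ \text{ in }B_\rho\times(-R^2,0).
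\]
\end{definition}

We omit $R$ from the notation, since no constant will depend on it. If $v,\hat v$ are normalized solutions, then $w=\hat v^{\hat z}-v^z$ belongs to $\cD(M)$ as soon as $|w|\le M$ and $|\hat f^{\hat z}-f^z|\le Mx_n^4$. Indeed, the open set $\{w>0\}$ does not meet the coincidence set of $\hat v^{\hat z}$, so $\cH w\le\hat f^{\hat z}-f^z$ there by \eqref{eq:v}. The same argument applies to $-w$. In particular, $v^z\in\cD(M)$ for some $M$.

By Caccioppoli's inequality, every $w\in\cD(M)$ satisfies
\begin{equation}\label{eq:cacc}
\int_{-R^2}^0\int_{B_{\rho/2}}|\D w|^2\le CM^2 .
\end{equation}
Together with interior estimates, this shows that any sequence in $\cD(M)$, on a fixed cylinder, has a subsequence converging locally uniformly in $\{x_n\neq0\}$ to some $w\in\cD(M)$. We refer to this as \emph{convergence in $\cD(M)$}. By dominated convergence, it implies convergence of the rescalings at each fixed $r$ in $L^2(\gamma)$. Similarly, $r\mapsto w_r$ is continuous in $L^2(\gamma)$. Since $v$ is Lipschitz, taking limits of difference quotients shows that $\pa_\xi v^z\in\cD(C|\xi|)$.

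Let $w\in\cD(M)$. The function
\[
F_w=Mx_n^4+2|\D\zeta||\D w|+|\Delta\zeta||w|
\]
is an upper bound for $\cH(\zeta w^\pm)$ everywhere, and for $|\cH(\zeta w)|$ in $\{x_n\ne0\}$. We put $r=e^{-s}$, $W(s)=w_r$, and $G(s)=2r^2F_w(\sqrt2\,r\,\cdot,-r^2)$. In these variables the heat equation becomes
\begin{equation}\label{eq:OU}
\pa_sW=\Delta W-X\cdot\D W,
\end{equation}
and $G$ bounds the right-hand sides. The terms with derivatives of $\zeta$ are supported in $\{|X|\ge c/r\}$. Hence \eqref{eq:cacc} gives
\begin{equation}\label{eq:G}
\int_s^{s+1}\|G\|\le CMe^{-6s},\qquad C=C(n,\rho).
\end{equation}
Adding the energy inequalities for the subsolutions $W^\pm$, we obtain
\begin{equation}\label{eq:en}
\frac d{ds}\|W\|^2\le-2\|\D W\|^2+2\|G\|\|W\|
\end{equation}
in the sense of distributions. If $\vp\in H^1(\gamma)$ vanishes on $\{X_n=0\}$, it is a valid test function in each half-space, and so
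\begin{equation}\label{eq:test}
\Big|\frac d{ds}(W,\vp)+(\D W,\D\vp)\Big|\le\|G\|\|\vp\| .
\end{equation}
Finally, \eqref{eq:G} and \eqref{eq:en} imply
\begin{equation}\label{eq:forward}
\sup_{s\ge s_0}\|W(s)\|+\Big(\int_{s_0}^\infty\|\D W\|^2\Big)^{1/2}\le C\big(\|W(s_0)\|+Me^{-6s_0}\big).
\end{equation}

\subsection{The monotonicity formula}
We need the formula for the two homogeneities $k=1,2$. Let
\[
\vp_1(y)=|y|,\qquad \vp_2(y)=|y|-\frac{y^2}{\sqrt{2\pi}},
\]
and
\[
\cL_1=\operatorname{span}\{|X_n|\},\qquad \cL_2=\operatorname{span}\{\vp_2(X_n),X_1|X_n|,\dots,X_{n-1}|X_n|\}.
\]
Let $\Pi_k$ be the orthogonal projection of $L^2(\gamma)$ onto $\cL_k$. We define
\begin{gather*}
J_k(F)=\|\Pi_kF\|^2-\|F-\Pi_kF\|^2=2\|\Pi_kF\|^2-\|F\|^2,\\
B_k(F)=\|\D F\|^2-k\|F\|^2,\qquad \cN_k=\cP_k+|X_n|\,\cP_{k-1}.
\end{gather*}

\begin{lemma}\label{lem:spec}
There is $c>0$ such that for $k=1,2$ and every $F\in H^1(\gamma)$ that is even in $X_n$,
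\begin{equation}\label{eq:spec}
B_k(F-\Pi_kF)-B_k(\Pi_kF)\ge c\,\dist(F,\cN_k)^2,
\end{equation}
where the distance is taken in $L^2(\gamma)$. Moreover, $\Pi_k=0$ on $\cP_k$, $J_1(1)>0$, and $J_2(\ell)\ge c\|\ell\|^2$ for every affine function $\ell(X')$.
\end{lemma}

\begin{proof}
Using $\mean{|y|}=\sqrt{2/\pi}$, $\mean{y^2}=1$, $\mean{|y|^3}=2\sqrt{2/\pi}$, and $\mean{y^4}=3$, we compute
\begin{align*}
\mean{\vp_1}^2&=\frac2\pi,&\|\vp_1-\mean{\vp_1}\|^2&=1-\frac2\pi,&\|\vp_1'\|^2-\|\vp_1\|^2&=0,\\
\mean{\vp_2}^2&=\frac1{2\pi},&\|\vp_2-\mean{\vp_2}\|^2&=1-\frac3\pi,&\|\vp_2'\|^2-2\|\vp_2\|^2&=\frac3\pi-1<0,
\end{align*}
and $(\vp_2,y^2-1)=0$. Thus, for $j=1,2$, the expansion of $\vp_j-\mean{\vp_j}$ contains only Hermite polynomials of degree at least $2j$. Since $\pi<7/2$, we also have
\begin{equation}\label{eq:angle}
\|\vp_j-\mean{\vp_j}\|\le\theta\mean{\vp_j}\quad\text{for some }\theta<1 .
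\end{equation}
These facts give the last sentence of the lemma.

All the terms in \eqref{eq:spec} split along the expansion of $F$ in Hermite polynomials of $X'$. We may therefore assume that $F=h(X')p(X_n)$, where $h$ is a normalized Hermite polynomial of degree $m$ and $p$ is even. With $j=k-m$, we have $B_k(F)=\|p'\|^2-j\|p\|^2$.

\medskip\noindent\emph{Case 1.} Suppose $j\le0$. Then $\Pi_kF=0$, and $F$ contains only Hermite polynomials of degree at least $k$. Hence $B_k(F)\ge\dist(F,\cP_k)^2$.

\medskip\noindent\emph{Case 2.} Suppose $j\in\{1,2\}$. Write $p=\lambda\vp_j+q$ with $q\perp\vp_j$, so that $\Pi_kF=\lambda h\vp_j$. If $j=1$, then $B_k(\Pi_kF)=0$ and $\Pi_kF\in\cN_k$. If $j=2$, then $-B_k(\Pi_kF)\ge c\|\Pi_kF\|^2$. Let $q_*$ be the part of the Hermite expansion of $q$ of degree at least $2j$. From $q\perp\vp_j$ and \eqref{eq:angle} we get $|\mean q|\le\theta\|q_*\|$. Therefore
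\[
B_k(hq)=\|q'\|^2-j\|q\|^2\ge j\big(\|q_*\|^2-\mean q^2\big)\ge c\big(\|q_*\|^2+\mean q^2\big).
\]
Since $h(q-\mean q-q_*)\in\cP_k$, this proves \eqref{eq:spec}.
\end{proof}

\begin{theorem}\label{thm:mono}
For $w\in\cD(M)$ and $k=1,2$, let
\[
\Phi_k(r,w)=r^{-2k}J_k(w_r).
\]
There are $c>0$ and $C_0=C_0(n,\rho)$ such that for $0<r<r'<R$,
\begin{equation}\label{eq:mono}
\Phi_k(r,w)\ge\Phi_k(r',w)-C_0M^2r'^2+c\int_r^{r'}\dist(\varrho^{-k}w_\varrho,\cN_k)^2\,\frac{d\varrho}\varrho .
\end{equation}
In particular, the limit $\Phi_k(0+,w)\in(-\infty,\infty]$ exists.
\end{theorem}

\begin{proof}
Let $L=\Pi_kW$. The elements of $\cL_k$ vanish on $\{X_n=0\}$, so \eqref{eq:test} gives
\[
\frac d{ds}\|L\|^2\ge-2(\D W,\D L)-2\|G\|\|L\| .
\]
We combine this with \eqref{eq:en}. Writing $B_k(\cdot,\cdot)$ for the bilinear form of $B_k$, we obtain
\begin{align*}
\frac d{ds}\Big[e^{2ks}\big(2\|L\|^2-\|W\|^2\big)\Big]
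&\ge2e^{2ks}\big[B_k(W)-2B_k(W,L)\big]-6e^{2ks}\|G\|\|W\|\\
&=2e^{2ks}\big[B_k(W-L)-B_k(L)\big]-6e^{2ks}\|G\|\|W\| .
\end{align*}
Now we integrate, and use Lemma~\ref{lem:spec}, \eqref{eq:G}, and $\|W\|\le M$.
\end{proof}

\subsection{The limit as $r\to0$}
We will show that the nonlinear condition $\Phi_k(0+,w)\le0$ is equivalent to a linear one. This requires a compactness lemma.

\begin{lemma}\label{lem:blow}
Let $w\in\cD(M)$ and $r_j\to0$, and suppose that $m_j=\|w_{r_j}\|\ge\delta r_j^2$ for some $\delta>0$. Then a subsequence of $W_j(s)=w_{r_je^{-s}}/m_j$ converges in $L^2(\gamma)$ for every $s>0$, and locally uniformly in $\{X_n\ne0,\ s>0\}$. The limit $\overline W$ is locally bounded and belongs to $L^2_{\rm loc}((0,\infty);H^1(\gamma))$. It solves \eqref{eq:OU} in $\{X_n\ne0\}$, and $\overline W^\pm$ are subsolutions in $\R^n\times(0,\infty)$. If in addition $\|\Pi_kw_{r_j}\|\ge\delta m_j$, then $\Pi_k\overline W(s)\ne0$ for all small $s>0$.
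\end{lemma}

\begin{proof}
By \eqref{eq:forward}, $\sup_{s\ge0}\|W_j(s)\|$ and $\int_0^\infty\|\D W_j\|^2$ are bounded, and the right-hand sides in the equations for $W_j$ tend to zero. The local maximum principle for subsolutions shows that the $W_j$ are locally uniformly bounded for $s>0$. Interior estimates give a limit $\overline W$ off the hyperplane, and it inherits the equation and the inequalities. By comparison, $|W_j(s)|\le S(s)|W_j(0)|+E_j$ with $\|E_j\|\to0$. Since $S(s)$ is compact, the functions $W_j(s)^2$ are uniformly integrable, which gives the convergence in $L^2(\gamma)$. Finally, \eqref{eq:test} yields $\|\Pi_kW_j(s)-\Pi_kW_j(0)\|\le C\sqrt s+o(1)$.
\end{proof}

For $k=1,2$ we define the \emph{linear} space
\[
\cF_k=\big\{w:\ \|\Pi_kw_r\|=o(r^k)\text{ as }r\to0\big\}.
\]

\begin{proposition}\label{prop:alt}
For $w\in\cD(M)$ and $k=1,2$, the following are equivalent:
\begin{enumerate}
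\item $w\in\cF_k$;
\item $\Phi_k(0+,w)\le0$;
\item $\Phi_k(r,w)\le C_0M^2r^2$ for all $r\in(0,R)$.
\end{enumerate}
They imply $\|w_r\|=O(r^k)$. If instead $0<\Phi_k(0+,w)<\infty$, then every limit in Lemma~\ref{lem:blow} has the form $\overline W=e^{-ks}b(X')|X_n|$ with $0\ne b\in\cP_{k-1}$.
\end{proposition}

\begin{proof}
Clearly (1) implies (2), and (2) is equivalent to (3) by \eqref{eq:mono}. Since $\Phi_k$ is bounded below as $r\to0$, we have
\begin{equation}\label{eq:below}
\|w_r\|^2\le2\|\Pi_kw_r\|^2+Cr^{2k}.
\end{equation}
Thus (1) implies $\|w_r\|=O(r^k)$.

Suppose now that $\Phi_k(0+,w)<\infty$, and that $\|\Pi_kw_{r_j}\|\ge\delta r_j^k$ for some $\delta>0$ and $r_j\to0$. We will show that $\overline W$ has the stated form and that $\Phi_k(0+,w)>0$. This proves both remaining assertions.

By \eqref{eq:below}, all the hypotheses of Lemma~\ref{lem:blow} hold. The integral in \eqref{eq:mono} converges at $0$ and $m_j\ge\delta r_j^k$, so $\overline W(s)\in\cN_k$ for a.e.\ $s>0$. Every $F\in\cN_k$ satisfies $\Delta F-X\cdot\D F=-kF$ in $\{X_n\ne0\}$. Hence \eqref{eq:OU} gives
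\[
\overline W=e^{-ks}\big(P+b|X_n|\big),\qquad P\in\cP_k,\quad b\in\cP_{k-1},
\]
with $P$ and $b$ independent of $s$. Here $b\ne0$, because $\Pi_k\overline W\neq0$ and $\Pi_kP=0$.

Since $\overline W^+$ is a subsolution, $b\ge0$ at the points of $\{X_n=0\}$ where $P>0$. Similarly, $b\le0$ where $P<0$. So the polynomial $b(X')P(X',0)$ is nonnegative. It is also odd in $X'$, and therefore it vanishes. Thus $P(X',0)\equiv0$, which for $P\in\cP_k$ means $P=0$. It follows that $\overline W(1)\in\cL_k$, and
\[
\frac{(r_j/e)^{2k}}{m_j^2}\,\Phi_k(r_j/e,w)\to J_k(\overline W(1))=\|\overline W(1)\|^2>0 .
\]
The factor in front of $\Phi_k$ is bounded, so $\Phi_k(0+,w)>0$.
\end{proof}

Condition (3) passes to the limit, and the bound $\|w_r\|=O(r^2)$ implies $w\in\cF_1$. This gives the following.

\begin{corollary}\label{cor:closed}
The set $\cF_k\cap\cD(M)$ is closed under convergence in $\cD(M)$, and $\cF_2\cap\cD(M)\subset\cF_1$.
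\end{corollary}

\section{Simple points of the free boundary}\label{sec:simple}

For a solution $u$ with normalization $v$, let
\[
\Sigma(u)=\{z\in\cM_T:\ v^z\in\cF_2\}.
\]
This set does not depend on $\rho$ or $\zeta$, and it is contained in $\Lambda(u)$ by Proposition~\ref{prop:alt}. In this section we take $K$ to be a compact neighborhood of the point under consideration.

\begin{lemma}\label{lem:Sigma}
We have $\Gamma(u)\setminus\Gamma_{3/2}(u)=\Gamma(u)\cap\Sigma(u)$. If $z\in\Sigma(u)$, then $\pa_ev^z\in\cF_1$ for every $e\in\R^{n-1}$.
\end{lemma}

\begin{proof}
If $z\in\Sigma(u)$, then $\|v_r^z\|=O(r^2)$, so $z$ is not regular. Conversely, let $z\in\Gamma(u)$ be non-regular. Then $\Phi_2(0+,v^z)<\infty$ by Proposition~\ref{prop:known}(1). If this limit were positive, Proposition~\ref{prop:alt} would give a limit $e^{-2s}b(X')|X_n|$ with $b\ne0$ linear. By \eqref{eq:v}, this limit is a supersolution, which requires $b\le0$. This is impossible, so $z\in\Sigma(u)$.

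For the last claim, we integrate by parts:
\[
\sqrt2\,r\big((\pa_ev^z)_r,|X_n|\big)=\big(v_r^z,(e\cdot X')|X_n|\big)+O(e^{-c/r^2})=o(r^2).\qedhere
\]
\end{proof}

\begin{definition}[Simple points]
A point $z\in\Sigma(u)$ is \emph{simple} if
\[
\pa_tv^z\notin\cF_1\qquad\text{and}\qquad\pa_ev^z\notin\cF_2\ \text{ for all }e\in\R^{n-1}\setminus\{0\}.
\]
\end{definition}

By Lemma~\ref{lem:Sigma} and Corollary~\ref{cor:closed}, at a simple point we have
\begin{equation}\label{eq:simple}
\pa_\xi v^z\notin\cF_2\quad\text{for all }\xi\in\R^n\setminus\{0\}.
\end{equation}

\subsection{Stability}
We measure the distance between two pairs $(g,\psi)$ in the norm of $C(\pa_p\Omega_T)\times C^7(\cM_T)$.

\begin{theorem}\label{thm:stable}
Let $u$ be the solution corresponding to $(g,\psi)$.
\begin{enumerate}
\item Let $(g_i,\psi_i)\to(g,\psi)$, $z_i\in\Sigma(u_i)$, and $z_i\to z\in\cM_T$. Then $z\in\Sigma(u)$. If $z$ is simple, then so is $z_i$ for large $i$.
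\item Every simple point $z$ has a neighborhood that contains exactly one point of $\Sigma(\hat u)$ whenever $(\hat g,\hat\psi)$ is close enough to $(g,\psi)$. This point is simple. In particular, $z$ is isolated in $\Sigma(u)$.
\end{enumerate}
\end{theorem}

\begin{proof}
By \eqref{eq:comp} and interior estimates, $v_i^{z_i}\to v^z$ and $\pa_{\xi_i}v_i^{z_i}\to\pa_\xi v^z$ in $\cD(M)$ for some $M$, whenever $\xi_i\to\xi$. So (1) follows from Corollary~\ref{cor:closed}.

If uniqueness in (2) fails, there are $(g_i,\psi_i)\to(g,\psi)$ and distinct points $z_i,z_i'\in\Sigma(u_i)$ tending to $z$. The functions
\[
\frac{v_i^{z_i'}-v_i^{z_i}}{|z_i'-z_i|}
\]
belong to $\cF_2\cap\cD(M)$ for a fixed $M$. A subsequence converges to $\pa_\xi v^z$ for some unit vector $\xi$. By Corollary~\ref{cor:closed}, this contradicts \eqref{eq:simple}.

For existence we use the degree. Choose $M$ so that $\pa_\xi v^z\in\cD(M)$ for $|\xi|=1$, and so that the functions $w_\xi$ and $\hat v^{z+\e\xi}$ below belong to $\cD(M)$. By \eqref{eq:simple} and Proposition~\ref{prop:alt}, for each unit $\xi$ there is $r$ with $\Phi_2(r,\pa_\xi v^z)>C_0M^2r^2$. This is an open condition on $\xi$. By \eqref{eq:mono} and compactness, there are $c,r_1>0$ such that
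\[
\Phi_2(r_1,\pa_\xi v^z)\ge3c\ \text{ for all }|\xi|=1,\qquad C_0M^2r_1^2\le c .
\]
In particular, the linear map $\xi\mapsto\Pi_2(\pa_\xi v^z)_{r_1}$ is an isomorphism from $\R^n$ onto $\cL_2$. Take $\e>0$ small, then $(\hat g,\hat\psi)$ close to $(g,\psi)$ depending on $\e$, and set
\[
w_\xi=\e^{-1}\big(\hat v^{z+\e\xi}-v^z\big),\qquad|\xi|\le1 .
\]
Then $(w_\xi)_{r_1}$ is uniformly close to $(\pa_\xi v^z)_{r_1}$. By \eqref{eq:mono}, we have $\Phi_2(r,w_\xi)\ge c$, and hence
\[
2\|\Pi_2(w_\xi)_r\|^2\ge cr^4\qquad\text{for }|\xi|=1,\ 0<r\le r_1 .
\]
The map $\xi\mapsto\Pi_2(w_\xi)_r$ has degree $\pm1$ on the unit ball for $r=r_1$, and by homotopy for all $r\le r_1$. Since $\Pi_2v_r^z=o(r^2)$, the same holds for $\xi\mapsto\Pi_2\hat v_r^{z+\e\xi}$ when $r$ is small. So this map vanishes at some $\xi_r$ with $|\xi_r|<1$, and $\Phi_2(r,\hat v^{z+\e\xi_r})\le0$. By \eqref{eq:mono},
\[
\Phi_2(r',\hat v^{z+\e\xi_r})\le C_0M^2r'^2\qquad\text{for all }r'>r .
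\]
If $\xi$ is a limit point of $\xi_r$ as $r\to0$, then $z+\e\xi\in\Sigma(\hat u)$ by Proposition~\ref{prop:alt}. This point is simple by (1).
\end{proof}

\subsection{The free boundary near a simple point}
The following lemma turns information at one past time into monotonicity in a full neighborhood. The barrier argument is that of \cite{ACS08} and \cite[Chapter 11]{DGPT17}.

\begin{lemma}\label{lem:pos}
Let $z\in K$, $\xi\in\R^n$, $r_j\to0$, and $m_j\ge\delta r_j$ with $\delta>0$. Suppose that $(\pa_\xi v^z)_{r_j}/m_j\to\Theta$ in $L^2(\gamma)$, where $\Theta>0$ a.e. Then $v$ is nondecreasing in the direction $\xi$ in a neighborhood of $z$ in $\cM_T$.
\end{lemma}

\begin{proof}
For small $h>0$, the functions $w^h=(v^{z+h\xi}-v^z)/h$ are continuous and satisfy the inequalities of Definition~\ref{def:D} for $|t|<\rho^2$, with a fixed $M$. By \eqref{eq:v}, $w^h\ge0$ on the coincidence set of $v^z$, and $\cH w^h\ge-Mx_n^4$ off that set. Choose $h_j^*\to0$ so that $\|w^h_{r_j}-(\pa_\xi v^z)_{r_j}\|\le m_j/j$ for $h<h_j^*$. It suffices to show that, for every choice of $h_j\in(0,h_j^*)$, the functions
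\[
w_j(x,t)=(\zeta w^{h_j})(r_jx,r_j^2t)/m_j
\]
are nonnegative on $B_1'\times(-1/4,1/4)$ for large $j$.

Let $U_j$ solve the heat equation in $\R^n\times(-1,1)$, with initial value $w_j^-(\cdot,-1)$ and right-hand side $r_j^2F_{w^{h_j}}(r_jx,r_j^2t)/m_j$. Then $w_j^-\le U_j$. The initial values tend to $0$ in $L^2(e^{-|x|^2/4}dx)$, and the heat kernel at times less than $2$ belongs to $L^2(e^{|x|^2/4}dx)$. The right-hand side contributes $O(r_j^5)$ on compact sets. Hence $U_j\to0$ locally uniformly in $\R^n\times(-1,1)$.

In $\{x_n>0\}$, the function $w_j+U_j$ is nonnegative and supercaloric, and its initial value tends to $\Theta(\cdot/\sqrt2)$. Let $d=(8n)^{-1/2}$. Comparing with the solution of the Dirichlet problem in the half-space, we find $c>0$ such that for large $j$,
\[
w_j\ge c\quad\text{on }\{|x'|\le2,\ |x_n|=d,\ |t|\le1/2\}.
\]
Given $(x_0',t_0)\in B_1'\times(-1/4,1/4)$, consider
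\[
w_j+c\big(|x'-x_0'|^2+t_0-t-nx_n^2\big)\quad\text{in }\big\{|x'-x_0'|<\tfrac12,\ |x_n|<d,\ t_0-\tfrac14<t\le t_0\big\}.
\]
Applying $\cH$ to the expression in parentheses gives $1$. So, for large $j$, this function is supercaloric off the rescaled coincidence set, and it is nonnegative on that set. It is at least $7c/8$ where $|x_n|=d$, and at least $c/8-o(1)$ on the rest of the parabolic boundary. By the minimum principle, $w_j(x_0',0,t_0)\ge0$.
\end{proof}

\begin{theorem}\label{thm:structure}
Let $z=(x_0',t_0)\in\Sigma(u)$ be simple. Then $z\in\Gamma(u)$, and conclusion {\rm(3)} of Theorem~\ref{mthm:I} holds at $z$. Near $z$, all other free boundary points are regular, and
\[
\Gamma(u)=\{t=\tau(x')\},
\]
where $\tau$ is a $C^1$ function whose gradient vanishes exactly at $x_0'$.
\end{theorem}

\begin{proof}
We write $v$ for $v^z$, and $Y(r)=(\pa_tv)_r$. Since $\Phi_1(0+,\pa_tv)>0$, there is $\delta>0$ such that for small $r$,
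\begin{equation}\label{eq:Y}
\|Y(r)\|\ge\delta r,\qquad\|Y(r)\|^2\le2\|\Pi_1Y(r)\|^2 .
\end{equation}

Suppose first that $z\notin\Gamma(u)$. Then $z$ is an interior point of $\Lambda(u)$, and near it $v$ is smooth in $\{x_n\ge0\}$. The nonpositive function $\pa_nv(x',0+,t)$ vanishes at the origin, because $\|v_r\|=O(r^2)$. So its time derivative vanishes there too. This gives $\|Y(r)\|=O(r^2)$, contrary to \eqref{eq:Y}. Hence $z\in\Gamma(u)$, and its frequency $\kappa$ is at least $2$.

Let $r_j\to0$. By \eqref{eq:Y} and Lemma~\ref{lem:blow}, along a subsequence $Y(r_je^{-s})/m_j\to\overline Y(s)$, where $m_j=\|Y(r_j)\|$ and $\overline Y\not\equiv0$. We claim that there is a sign $\beta=\pm1$ such that Lemma~\ref{lem:pos} applies to $\xi=(\eta,\beta)$ for every $\eta\in\R^{n-1}$.

\medskip\noindent\emph{Case 1.} Suppose $\kappa\ge3$. By Proposition~\ref{prop:known} and Lemma~\ref{lem:gap}, a subsequence of $r_j^{-3}v(r_jx,r_j^2t)$ converges to a function $P$ of the form \eqref{eq:P3}, and $P=0$ if $\kappa>3$. The first derivatives converge off the hyperplane. Since $r_j/m_j$ is bounded, $\overline Y$ is a nonnegative multiple of $\pa_tP=c|x_n|$, written in the variables $(X,s)$. As $\overline Y\not\equiv0$, we get $\kappa=3$ and $c>0$, and $\overline Y(1)$ is a positive multiple of $|X_n|$.

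For $\eta\ne0$ we have $\Phi_2(0+,\pa_\eta v)>0$. The same argument, applied to $\pa_\eta v$ with $k=2$, shows that $\pa_\eta P\not\equiv0$. Thus $A>0$.

Applying \eqref{eq:forward} to $v$, we find for each small $r$ a radius $r'\in[r,2r]$ with $\|(\pa_\eta v)_{r'}\|\le Cr^2$. Applying it to $\pa_\eta v$, we get $\|(\pa_\eta v)_r\|\le Cr^2$. So the claim holds with $\beta=1$, the radii $r_j/e$, and $\Theta=\overline Y(1)$.

\medskip\noindent\emph{Case 2.} Suppose $\kappa<3$. Then $\kappa=2$, and we may assume that the blow-up $P$ along $r_j$ exists and has the form \eqref{eq:P2}. For $t<0$, the coincidence set of $P$ is empty if $c>0$. If $c=0$, it is $\ker A\times(-\infty,0)$, with $A\neq0$. The rescaled coincidence sets of $v$ can accumulate only on this set, and $\cH\pa_tv=\pa_tf$ away from them. Hence $\overline Y$ solves \eqref{eq:OU} off a subspace of $\R^n$ of codimension at least $2$. Such a set is removable for locally bounded solutions, so
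\[
\overline Y(s)=S(s-s_0)\overline Y(s_0)\qquad\text{for }s\ge s_0>0.
\]
Choose $s_0$ with $\overline Y(s_0)\ne0$. If its mean were zero, we would have $\|\Pi_1\overline Y(s_0)\|^2\le(1-2/\pi)\|\overline Y(s_0)\|^2$, which contradicts \eqref{eq:Y}. Therefore $\overline Y(s)$ tends to a nonzero constant as $s\to\infty$. A diagonal argument gives radii $r_j'\to0$ such that $Y(r_j')/\|Y(r_j')\|$ tends to a constant $\beta=\pm1$ in $L^2(\gamma)$.

Since $\overline Y$ is not a multiple of $e^{-s}|X_n|$, Proposition~\ref{prop:alt} shows that $\Phi_1(0+,\pa_tv)=\infty$. Thus $\|Y(r)\|/r\to\infty$. On the other hand, $\|(\pa_\eta v)_r\|=O(r)$ by Lemma~\ref{lem:Sigma} and Proposition~\ref{prop:alt}. So the claim holds with the radii $r_j'$ and $\Theta=1$.

\medskip
This proves the claim and, since $r_j$ was arbitrary, conclusion (3). Given $\e>0$, the cone $\{(\eta,s):\beta s\ge\e|\eta|\}$ is contained in the convex cone generated by finitely many vectors $(\eta,\beta)$. So, on the thin space near $z$, the function $v$ is nondecreasing in all directions of this cone. It follows that $\Gamma(u)$ is a graph $t=\tau(x')$ near $z$, and that the Lipschitz constant of $\tau$ in a ball centered at $x_0'$ tends to zero with the radius.

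By Theorem~\ref{thm:stable} and Lemma~\ref{lem:Sigma}, all other points of $\Gamma(u)$ near $z$ are regular. By Proposition~\ref{prop:known}(3), $\tau$ is $C^1$ with nonzero gradient away from $x_0'$. Hence $\tau$ is $C^1$ near $x_0'$ as well, with $\D\tau(x_0')=0$.
\end{proof}

\section{Generic regularity of the free boundary}\label{sec:generic}

For $a=(a_0,a')\in\R\times\R^{n-1}$, let $\ell_a(x')=a_0+a'\cdot x'$. We perturb the obstacle by $\theta(t)\ell_a(x')$, where $\theta$ is close to a step function. Just after the step, the solution has hardly moved, and so the normalized solution has changed by almost exactly $\ell_a$. The next lemma makes this precise, uniformly over all solutions.

\begin{lemma}\label{lem:step}
There are $C_1=C_1(\Omega)$ and $r_0=r_0(\Omega,\rho)\in(0,\rho/2)$ with the following property. Suppose that
\[
K(t_1)=K\cap\{r_0^2\le t-t_1\le2r_0^2\}
\]
is nonempty. Then there is a polynomial $\theta(t)$, depending only on $\Omega,T,\rho,t_1$, such that the following holds. Let $u,\hat u$ be any two solutions with the same data and with obstacles $\psi$ and $\psi-\theta\ell_a$, where $a\ne0$. For $z=(x',t)\in K(t_1)$, let $h=\hat v^z-v^z$ and $r_z=(t-t_1)^{1/2}$. Then $h\in\cD(C_1|a|)$ for some $R>r_z$, and
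\begin{equation}\label{eq:step}
\Phi_2(r_z,h)\ge C_0(2C_1|a|)^2r_z^2+|a|^2 .
\end{equation}
If $a'=0$, then \eqref{eq:step} also holds with $\Phi_1$ in place of $\Phi_2$.
\end{lemma}

\begin{proof}
Let $0<\delta<r_0^2$. By the Weierstrass theorem there is a polynomial $\theta$ with
\[
|\theta|\le2\ \text{ on }[0,T],\qquad|\theta|\le\delta\ \text{ on }[0,t_1-2\delta],\qquad\|\theta-1\|_{C^3([t_1-\delta,T])}\le\delta .
\]
The function $\hat v-v$ is the sum of the even part of $\hat u-u$ and $E(\theta\ell_a)$. By \eqref{eq:comp}, $|\hat u-u|\le C|a|$ with $C=C(\Omega)$. At times after $t_1-\delta$ we have
\[
|E(\theta\ell_a)-\ell_a|\le C\delta|a|,\qquad|\hat f-f|=\frac{x_n^4}{24}|\theta'''\ell_a|\le C\delta|a|x_n^4 .
\]
So $h\in\cD(C_1|a|)$ with $R^2=r_z^2+\delta$, and $C_1$ does not depend on $r_0$ or $\delta$.

Again by \eqref{eq:comp}, $|\hat u-u|\le C\delta|a|$ at time $t_1-2\delta$. Since $\hat u-u$ is caloric off the thin space and bounded by $C|a|$, it follows that
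\[
|\hat u-u|(\cdot,t_1)\le C|a|\big(\delta+e^{-cx_n^2/\delta}\big)\quad\text{in }(x',0)+B_\rho .
\]
Hence, for fixed $r_0$, we have $\|h_{r_z}-(\ell_a^z)_{r_z}\|=o(1)|a|$ as $\delta\to0$, uniformly in $z$ and in the solutions.

Up to an error $O(e^{-c/r_0^2})|a|$, the function $(\ell_a^z)_{r_z}$ equals $\ell_a(x')+\sqrt2\,r_z\,a'\cdot X'$. By Lemma~\ref{lem:spec}, for small $r_0$,
\[
\Phi_2(r_z,\ell_a^z)\ge c\,r_z^{-4}\big(\ell_a(x')^2+r_z^2|a'|^2\big)\ge c(\Omega)\,r_0^{-2}|a|^2 .
\]
If $a'=0$, we likewise have $\Phi_1(r_z,\ell_a^z)\ge c\,r_0^{-2}|a|^2$. We obtain \eqref{eq:step} by choosing first $r_0$ and then $\delta$ small.
\end{proof}

Now fix $g$, $\psi$, and $t_1$, with $\theta$ as in Lemma~\ref{lem:step}. Let $B\subset\R^n$ be a compact set such that $g$ is admissible for $\psi-\theta\ell_a$ for all $a\in B$. We denote the corresponding solutions by $u_a$ and their normalizations by $v_a$.

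\begin{proposition}\label{prop:lip}
If $a,\hat a\in B$, $z\in\Sigma(u_a)\cap K(t_1)$, and $\hat z\in\Sigma(u_{\hat a})\cap K(t_1)$, then
\[
|\hat a-a|\le C_2|\hat z-z| .
\]
Here $C_2$ depends only on $\Omega,T,K,\rho$, and on bounds for $\sup|g|$ and for the $C^7$ norms of the obstacles.
\end{proposition}

\begin{proof}
Let $w=v_{\hat a}^{\hat z}-v_a^z$ and $h=v_{\hat a}^{\hat z}-v_a^{\hat z}$. Since $\cF_2$ is linear, $w\in\cF_2$. Since $v_a$ is Lipschitz in $x$ and $t$, we have $|w-h|\le C|\hat z-z|$. The corresponding right-hand sides differ by at most $C|\hat z-z|x_n^4$.

Suppose that $|\hat z-z|<\e|\hat a-a|$. If $\e$ is small, then $w\in\cD(M)$ with $M=2C_1|\hat a-a|$, and \eqref{eq:step} gives
\[
\Phi_2(r_{\hat z},w)\ge\Phi_2(r_{\hat z},h)-C\e r_0^{-4}|\hat a-a|^2>C_0M^2r_{\hat z}^2 .
\]
This contradicts Proposition~\ref{prop:alt}.
\end{proof}

\begin{theorem}\label{thm:generic}
We have
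\begin{equation}\label{eq:area}
\int_B\#\big(\Sigma(u_a)\cap K(t_1)\big)\,da\le C_2^n\,|K| ,
\end{equation}
and for a.e.\ $a\in B$ all points of $\Sigma(u_a)\cap K(t_1)$ are simple.
\end{theorem}

\begin{proof}
Let $Z$ be the set of $z\in K(t_1)$ that belong to $\Sigma(u_a)$ for some $a\in B$. It is compact by Theorem~\ref{thm:stable}(1). By Proposition~\ref{prop:lip}, the parameter $a=\mathbf a(z)$ is unique, and $\mathbf a:Z\to\R^n$ is $C_2$-Lipschitz. We extend it to $\R^n$ with the same constant. Then \eqref{eq:area} follows from the area formula.

The area formula also shows that for a.e.\ $a$, every $z\in Z$ with $\mathbf a(z)=a$ is a density point of $Z$ at which $\mathbf a$ is differentiable and $D\mathbf a(z)$ is invertible. We claim that such a point $z$ is simple.

Let $\xi\ne0$ and $b=D\mathbf a(z)\xi\ne0$. As $z$ is a density point, there are $z_i\in Z$ and $\e_i\searrow0$ such that $(z_i-z)/\e_i\to\xi$. With $a_i=\mathbf a(z_i)$, we have $b_i=(a_i-a)/\e_i\to b$. Set
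\[
w_i=\frac{v_{a_i}^{z_i}-v_a^z}{\e_i},\qquad h_i=\frac{v_{a_i}^{z_i}-v_a^{z_i}}{\e_i}.
\]
Both sequences lie in $\cD(M)$ for a fixed $M$, with $R=r_0$. Along a subsequence they converge to limits $w$ and $h$, and
\[
\pa_\xi v_a^z=w-h .
\]
Since $w_i\in\cF_2$, Corollary~\ref{cor:closed} gives $w\in\cF_2\cap\cF_1$. On the other hand, \eqref{eq:step} and \eqref{eq:mono} give $\Phi_2(r,h_i)\ge|b_i|^2$ for all $r<r_0$. Thus $\Phi_2(0+,h)\ge|b|^2$ and $h\notin\cF_2$. Therefore $\pa_\xi v_a^z\notin\cF_2$ for every $\xi\ne0$.

It remains to show that $\pa_tv_a^z\notin\cF_1$. Choose $\xi$ so that $b=(1,0)$. Let $\tilde a_i=a+\e_ib$. We would like to apply the last assertion of Lemma~\ref{lem:step} with $\tilde a_i-a$, but the actual increment is $a_i-a=\e_ib_i$. This makes no difference: the proof of the lemma bounds $\|(h_i)_{r_{z_i}}-(\ell_{b_i}^{z_i})_{r_{z_i}}\|$ for every direction $b_i$, and $\ell_{b_i}\to\ell_b=1$. Hence
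\[
\liminf_{i\to\infty}\big[\Phi_1(r_{z_i},h_i)-C_0(2C_1|b_i|)^2r_{z_i}^2\big]\ge1 .
\]
By \eqref{eq:mono}, $\Phi_1(0+,h)\ge1$. So $h\notin\cF_1$, and therefore $\pa_\xi v_a^z\notin\cF_1$. By Lemma~\ref{lem:Sigma}, the spatial part of $\pa_\xi v_a^z$ lies in $\cF_1$. Consequently $\pa_tv_a^z\notin\cF_1$, and $z$ is simple.
\end{proof}

We can now prove the main theorems.

\begin{proof}[Proof of Theorem~\ref{mthm:II}]
Cover $K$ by finitely many nonempty sets $K(t_j)$. Let $\theta_j$ be the corresponding polynomials from Lemma~\ref{lem:step}, and let $d$ be the largest of their degrees. By Theorem~\ref{thm:stable}(1), the set of pairs $(q,z)\in\cA\times K$ with $z\in\Sigma(u_q)$ is closed, and so is its subset where $z$ is not simple. Hence the sets and the counting functions below are measurable.

For each $j$, we apply Theorem~\ref{thm:generic} on every translate of the $n$-dimensional subspace $\{\theta_j\ell_a:a\in\R^n\}$ of $\cA_d$. The constant $C_2$ is uniform for $q$ in a bounded set. By Fubini's theorem, for a.e.\ $q\in\cA$ all points of $\Sigma(u_q)\cap K$ are simple, and $\#(\Sigma(u_q)\cap K)$ is integrable over bounded subsets of $\cA$.

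For such $q$, Lemma~\ref{lem:Sigma} and Theorem~\ref{thm:structure} show that $\Sigma(u_q)\cap K$ is exactly the set of non-regular free boundary points in $K$. This proves (2). This set is compact and its points are isolated, so it is finite. The remaining conclusions in (1) follow from Proposition~\ref{prop:known}(3) and Theorems~\ref{thm:stable} and \ref{thm:structure}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mthm:I}]
For a compact $K\subset\cM_T$, let $\mathcal G_K$ be the set of admissible data for which all points of $\Sigma(u)\cap K$ are simple. It is relatively open by Theorem~\ref{thm:stable}(1).

To see that it is dense, let $g$ be admissible. After adding a small positive constant to $g$, we may assume that all small $q\in\cA_d$ belong to $\cA$. The polynomial
\[
\tilde q=\sum_{j\ge0}\frac{x_n^{2j}}{(2j)!}\,\pa_t^jq
\]
is caloric and equals $q$ on the thin space. So $u_q+\tilde q$ is the solution with obstacle $\psi$ and data $g+\tilde q$. Its normalization differs from that of $u_q$ by $\tilde q-Eq$, which is a polynomial divisible by $x_n^6$. Hence the two solutions have the same set $\Sigma$ and the same simple points. By the proof of Theorem~\ref{mthm:II}, $g+\tilde q\in\mathcal G_K$ for a.e.\ small $q$.

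The admissible data form a complete metric space. By Baire's theorem, the intersection of the sets $\mathcal G_K$ over an exhaustion of $\cM_T$ is a dense $G_\delta$ set. For data in this set, (1)--(4) follow as in the previous proof.
\end{proof}

\appendix
\section{Two examples}\label{sec:ex}

\begin{example}[Non-regular points cannot be removed]\label{ex:stable}
Let $\Omega=B_1$, $T=1$, $\psi=0$, and let $g$ be the restriction of the caloric polynomial
\[
|x'|^2+\tfrac12-t-\big(n-\tfrac12\big)x_n^2 .
\]
These data are admissible, and $u$ equals the polynomial for $t\le1/2$. At $z=(0,1/2)$ we have $v^z\in\cF_2$, while $\pa_tv^z=-1$ and $\pa_ev^z=2e\cdot x'$ for negative times. So $z$ is simple. By Theorems~\ref{thm:stable} and \ref{thm:structure}, every solution with nearby data has a non-regular free boundary point.
\end{example}

\begin{example}[Monotone families are not enough]\label{ex:mono}
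Take the solutions of Example~\ref{ex:stable} in dimension $2$, with data $g+\lambda$ for $|\lambda|<1/4$. For $n\ge3$, regard them as solutions in $B_1\times(0,1)$ that depend only on $(x_1,x_n,t)$. This family is increasing in $\lambda$. For every $\lambda$, the $(n-2)$-dimensional ball $\{x_1=x_n=0,\ t=1/2+\lambda\}$ consists of free boundary points of frequency $2$.
\end{example}

\end{document}
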